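\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ks}{\kappa^{\sharp}}
\newcommand{\pt}{\mathrm{pt}}
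\DeclareMathOperator{\Pin}{Pin}
\DeclareMathOperator{\SWF}{SWF}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator*{\colim}{colim}

\title[Connective K-Theory and Involutions]{Connective K-Theory and
Involutions on Spin Four-Manifolds with Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $W$ be a spin 4-manifold with $b_1=0$, closed or bounded by a rational
homology sphere, and let $\tau$ be an involution of odd type on $W$. The
equivariant 10/8-ths inequalities of Bryan and Montague improve Furuta's
bound by an additive constant. We show that the leading term improves when
$b_2^+(W/\tau)\le 2$. Let $P>0$ be $-\sigma(W)/8$, corrected by an invariant
of the boundary. If $b_2^+(W/\tau)=1$ then $b_2^+(W)\ge 2P-O(\log P)$, which
is sharp up to the error term. If $b_2^+(W/\tau)=2$ then
$b_2^+(W)\ge 2^{\lceil\log_2P\rceil}-O(\log P)$. No condition on the Floer
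spectrum of the boundary is needed. As an application, we obtain genus bounds
in every simply connected 4-manifold with $b_2^+=2$. For infinitely many
classes $A$ their leading term is $\frac38A^2$, in place of $\frac5{16}A^2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

This article concerns the intersection forms of smooth spin 4-manifolds that
carry an involution of odd type, such as spin double branched covers. Bryan
\cite{Bry98}, for closed manifolds, and Montague \cite{Mon22}, for manifolds
with boundary, proved that such a symmetry adds a constant to the 10/8-ths
inequality.

Our main theorem shows that the symmetry also improves the leading term,
provided the quotient has $b_2^+\le2$. The gain is a factor of up to two,
which is more than the 11/8-ths conjecture predicts. The proof applies
connective K-theory and its Adams operations to Montague's equivariant
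Bauer--Furuta map.

As an application we bound the genus of surfaces in 4-manifolds with
$b_2^+=2$, such as $\CC P^2\#\CC P^2$.

\subsection{Background}

Throughout, $W$ is a smooth, compact, connected, oriented spin 4-manifold
with $b_1(W)=0$, and
\[p=-\tfrac18\sigma(W),\qquad q=b_2^+(W).\]
For $W$ closed with $p>0$, the main statements are as follows:
\begin{align*}
&\text{11/8-ths conjecture:} && q\ge\tfrac32p,\\
&\text{Furuta \cite{Fur01}:} && q\ge p+1,\\
&\text{Hopkins--Lin--Shi--Xu \cite{HLSX22}:} && q\ge p+2,\ p+3\text{ or }p+4
\quad(p\ge4),
\end{align*}
where the last constant depends on $p$ modulo $16$. When $\partial W$ is a
spin rational homology sphere $(Y,\fs)$ and $q>0$, Manolescu \cite{Man14}
proved that $q\ge p-\kappa(Y,\fs)+1$ for an invariant $\kappa(Y,\fs)\in\QQ$.

An orientation-preserving smooth involution $\tau$ is of \emph{odd type} if it
preserves the spin structure and its lifts to the spin bundle have order four.
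We write $q=q_0+q_1$, where $q_0=b_2^+(W/\tau)$ and $q_1$ are the dimensions
of the $+1$ and $-1$ eigenspaces of $\tau$ on $H^2_+(W)$. The restriction of
$\tau$ to $Y$ is denoted by $\iota$.

Extending Bryan's work, Montague \cite[Theorem 1.11]{Mon22} defined an
invariant $\widetilde\kappa(Y,\fs,\iota)$ and proved that
\begin{equation}\label{eq:montague}
q\ge p-\widetilde\kappa(Y,\fs,\iota)+2+\#\{i:q_i\text{ is even}\}.
\end{equation}
This assumes that $q_0,q_1\ge1$, that $q_1$ avoids an exceptional value, and
that $(Y,\fs,\iota)$ is locally $\SWF$-$\langle j\mu\rangle$-spherical, which
is a condition on its Floer spectrum. Kato \cite{Kat22} and
Konno--Miyazawa--Taniguchi \cite{KMT} proved inequalities of the form
$q_1\ge\frac12p-\text{const}$. For fixed $q_0$ and fixed boundary, none of
these results gives more than $q_1\ge p+O(1)$.

\subsection{The Invariant $\ks$}

The boundary enters our inequalities through one rational number. It records
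the smallest quaternionic sphere that receives a local map from the
equivariant Floer spectrum.

\begin{theorem}\label{thm:kappa}
Every spin rational homology sphere with an involution of odd type has an
invariant $\ks(Y,\fs,\iota)\in\QQ$ with the following properties:
\begin{enumerate}
\item It is unchanged by equivariant spin rational homology cobordism.
\item $\ks(Y,\fs,\iota)\ge\kappa(Y,\fs)$.
\item Equality holds if the equivariant Floer spectrum is locally equivalent
to a quaternionic sphere, for example if $Y$ has an invariant metric of
positive scalar curvature.
\end{enumerate}
\end{theorem}

Equality also holds for all the Brieskorn spheres $\pm\Sigma(2,3,6m\pm1)$ with
the involutions studied in \cite{Mon22}, including those that fail the
sphericity condition (Example \ref{ex:brieskorn}). We set $\ks(\emptyset)=0$.

\subsection{Equivariant Relative Inequalities}

Let $\alpha(m)$ denote the number of ones in the binary expansion of $m$.

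\begin{theorem}\label{thm:main}
Let $\tau$ be an involution of odd type on $W$, and suppose that $\partial W$
is empty or a rational homology sphere $(Y,\fs,\iota)$. Then
\[P:=p-\ks(Y,\fs,\iota)\]
is an even integer. Suppose that $P>0$. Then $q_0\ge1$, and:
\begin{enumerate}
\item If $q_0=1$, then
\[q_1\ge 2P-2-2\alpha(P-2).\]
\item If $q_0=2$ and $N=\lceil\log_2P\rceil$, then
\[q_1\ge 2^N-4N+2.\]
\end{enumerate}
\end{theorem}

For $q_0\le2$, inequality \eqref{eq:montague} gives at best
$q_1\ge p-\widetilde\kappa+2$. Fix the boundary. Then part (1) is stronger for
all large $P$, and part (2) is stronger unless $P$ lies within $O(\log P)$
below a power of two. Neither part needs the sphericity condition or excludes
a value of $q_1$.

Both parts are close to the truth. For every even $p\ge4$ there are closed
examples with $(q_0,q_1)=(1,2p-2)$ and with $(q_0,q_1)=(2,2p-4)$
(Example \ref{ex:elliptic}). So (1) is sharp up to $2\alpha(p-2)$ for all $p$,
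and (2) is sharp up to $4N-2$ when $p=2^{N-1}+2$. Some restriction on $q_0$ is
necessary, since there are examples with $q_1=p$ and $q_0=p/2$.

\begin{corollary}\label{cor:eleven}
Suppose that $W$ is closed, has $p>0$, and admits an involution of odd type.
The 11/8-ths inequality $q\ge\frac32p$ holds in each of the following cases:
\begin{enumerate}
\item $q_0=1$ and $p\ge10$.
\item $q_0=2$ and $p\le\frac23(2^N-4N+4)$, where $N=\lceil\log_2p\rceil$.
\end{enumerate}
\end{corollary}

The second case covers asymptotically the first third of each interval
$(2^{N-1},2^N]$.

\subsection{Genus Bounds}

Let $X$ be a closed oriented smooth 4-manifold, $A\in H_2(X;\ZZ)$, and
$K\subset S^3$ a knot. Write $g_{X,A}(K)$ for the least genus of a connected
oriented smooth surface in $X\setminus\mathring B^4$ that bounds $K$ and
represents $A$. Let $\ks(K)$ be the invariant of the double branched cover of
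$K$ with its covering involution. It vanishes for the unknot.

\begin{theorem}\label{thm:genus}
Suppose that $H_1(X;\ZZ)=0$ and $b_2^+(X)=2$, and that $A$ is twice a
characteristic class. Let $K$ be any knot, and suppose that
\[P=\tfrac1{16}A^2-\tfrac14\sigma(X)-\tfrac18\sigma(K)-\ks(K)\]
is positive. Then, with $N=\lceil\log_2P\rceil$,
\[g_{X,A}(K)\ge\tfrac14A^2-\tfrac12\sigma(K)+2^N-4N.\]
In particular, if $A_0$ is characteristic and $A_0^2>0$, then
\[\limsup_{m\to\infty,\ m\text{ odd}}\
\frac{g_{X,2mA_0}(K)}{(2mA_0)^2}\ge\frac38.\]
\end{theorem}

The bounds of Bryan and of Montague \cite[Theorem 1.22]{Mon22} have leading
term $\frac5{16}A^2$, and the 11/8-ths conjecture would raise this to
$\frac{11}{32}A^2$. As far as we know, the leading term had not been improved
for $\CC P^2\#\CC P^2$; see \cite{MMRS} for that problem and for upper bounds.
For a concrete comparison, take closed surfaces in the class $(34,34)$ of
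$\CC P^2\#\CC P^2$. Bryan's and Montague's bounds give genus at least $720$,
the 11/8-ths conjecture would give $790$, and Theorem \ref{thm:genus} gives
$802$.

Theorem \ref{thm:main}(1) gives similar bounds when $b_2^+(X)=1$. We do not
pursue them, since adjunction inequalities are available for closed surfaces
in that case \cite{Str03,DHL}.

\subsection{Future Directions}

The examples above suggest the following statement.

\begin{question}\label{q:main}
Does every closed $W$ with an involution of odd type satisfy
$q_1+2q_0\ge2p$?
\end{question}

We fall short of this in three ways. For $q_0=1$ we prove it only up to a
logarithmic error. For $q_0=2$ we come equally close only when $p$ is just
above a power of two, and Remark \ref{rem:limit} shows that our obstruction
cannot remove the dependence on $\lceil\log_2p\rceil$. For $q_0\ge3$ we do not
improve \eqref{eq:montague}.

\subsection{Organization}

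Section \ref{sec:ktheory} computes the connective K-theory of a projective
space with an involution. Section \ref{sec:bu} proves the Borsuk--Ulam theorem
behind our inequalities. Section \ref{sec:floer} defines $\ks$ and proves
Theorems \ref{thm:kappa} and \ref{thm:main}, and Section \ref{sec:app}
contains the applications.

Several ingredients come from earlier work. The gauge theory is taken from
\cite{Mon22}. Turning a map of spheres into a cohomotopy problem on a
projective space is standard; see \cite{Sto89,BF04,HLSX22}. Maps from the
$\Pin(2)$-equivariant Floer spectrum to a sphere are used by Hakamada
\cite{Hak26} under the name of spectrum caps. Our argument for $q_0=1$ is a
cohomotopy counterpart of combining the wall-crossing, charge conjugation and
localisation formulas of Baraglia \cite{Bar24}, although we have not found the
resulting inequality in the literature. Lemma \ref{lem:constant} is a form of
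Adams's integrality theorem \cite{Ada61}, and is related to the splitting of
Davis and Mahowald \cite{DM84}.

\section{Equivariant K-Theory of Projective Spaces}\label{sec:ktheory}

In Section \ref{subsec:group} we fix notation. In Section \ref{subsec:ku} we
identify a K-theory group with an explicit lattice of polynomials, and in
Section \ref{subsec:sphere} we constrain the classes in it that come from
stable cohomotopy. Our reference for equivariant stable homotopy theory is
\cite{LMS86}.

\subsection{The Group $G$ and its Representations}\label{subsec:group}

Let $G=\Pin(2)\times_{\ZZ_2}\ZZ_4$, where $\Pin(2)=S^1\cup jS^1$, and let
$\mu$ generate $\ZZ_4$. Thus $\mu$ is central and $\mu^2=-1\in S^1$. Put
$c=j\mu$. Then
\[V:=G/S^1=\Gamma\times C,\qquad \Gamma=\langle\mu\rangle\cong\ZZ_2,\qquad
C=\langle c\rangle\cong\ZZ_2.\]
We use three real representations of $G$:
\begin{itemize}
\item the sign representation $\rho$ of $C$, on which $j=-1$ and $\mu=1$;
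\item the sign representation $\lambda$ of $\Gamma$, on which $j=-1$ and
$\mu=-1$;
\item the quaternions $\HH$, on which $\Pin(2)$ acts by left multiplication
and $\mu$ by right multiplication by $i$.
\end{itemize}
A finite-dimensional invariant space of spinors is a module over
$\HH\otimes_\RR\CC\cong M_2(\CC)$, so as a real representation it is a
multiple of $\HH$.

\begin{lemma}\label{lem:isotropy}
If $H\subset G$ meets $\Pin(2)$ trivially, then $\dim\HH^H\ge2$ and
$(\rho\oplus\lambda)^H\ne0$.
\end{lemma}

\begin{proof}
If $H\neq1$, it is generated by an element $g\mu$ with $g\in\Pin(2)$ and
$g^2=-1$. Since $g$ is conjugate to $i$ in $\HH$, the map $y\mapsto gyi$ fixes
a plane. The element $g\mu$ fixes $\rho$ if $g\in S^1$, and fixes $\lambda$
otherwise.
\end{proof}

For a compact Lie group $H$, a representation $U$ and a finite $H$-complex
$X$, we write $\pi_H^U(X)=\{X_+,S^U\}^H$ for stable cohomotopy. The Euler class
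$a_U\in\pi^U_H(\pt)$ is the second map in the cofibre sequence
\begin{equation}\label{eq:cofibre}
S(U)_+\longrightarrow S^0\longrightarrow S^U.
\end{equation}
Coefficients in an abelian group are introduced by smashing the representing
spectrum with a Moore spectrum.

For $k\ge1$ let $\PP=\PP_k=S(k\HH)/S^1\cong\CC P^{2k-1}$. Writing vectors as
$z+wj$ with $z,w\in\CC^k$, we find that $V$ acts on $\PP$ by
\[\mu[z:w]=[z:-w],\qquad c[z:w]=[\bar w:\bar z].\]
The $\Gamma$-fixed set consists of $F_0=\{w=0\}$ and $F_1=\{z=0\}$. These are
two copies of $\CC P^{k-1}$, exchanged by $c$.

\subsection{Connective K-Theory}\label{subsec:ku}

Let $\cO$ be the ring of $2$-adic integers and $\nu$ the $2$-adic valuation.
Let $ku$ be $2$-completed connective complex K-theory, so that $ku_*=\cO[v]$.
We normalize Chern classes by $L=1+v\,c_1(L)$ for line bundles $L$. For every
odd integer $\ell$, the Adams operation $\psi^\ell$ is a ring map of $ku$ with
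$\psi^\ell(L)=L^\ell$.

Let $ku_\Gamma$ be the Borel theory, represented by $F(E\Gamma_+,ku)$. With
$\zeta=\lambda\otimes\CC$ and $x=c_1(\zeta)$, its coefficient ring is
\[B=ku^*(B\Gamma)=ku^*[[x]]/(2x+vx^2).\]
The Thom isomorphism $ku_\Gamma^{*+2\lambda}\cong ku_\Gamma^{*+2}$ takes
$a_\lambda^2$ to $x$. Therefore
\[\cT(X):=\colim_m\,ku_\Gamma^{m\lambda}(X),\]
formed along multiplication by $a_\lambda$, is the degree zero part of
$ku^*_\Gamma(X)[x^{-1}]$.

Fix $n\ge0$ and put $E=(2n+1)\lambda$. Set $s=t^2-t$, and define
\[\cA=\cO[t]/(s^k),\qquad
\cM=\bigoplus_{i=0}^{2k-1}2^{\max(0,\,i-n)}\,\cO\,t^i\ \subset\ \cA.\]
Let $e_0,e_1\in\cA$ be the idempotents of the decomposition
$\cA=\cO[t]/(t^k)\times\cO[t]/((t-1)^k)$. Let $L$ be the tautological bundle
on $\PP$, made $\Gamma$-equivariant by $(z,w)\mapsto(z,-w)$.

\begin{proposition}\label{prop:ku}
The following statements hold:
\begin{enumerate}
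\item $\cT(\PP)\cong\cA$ as rings, with $L$ corresponding to $1-2t$.
\item $ku_\Gamma^{E+1}(\PP)=0$. The map $ku_\Gamma^E(\PP)\to\cT(\PP)$ is
injective with image $\cM$, and it takes $a_E$ to $1$.
\item The operations $\psi^\ell$ and $c$ act on $\cA$ as $\cO$-algebra maps
that preserve $\cM$, with $\psi^\ell(L)=L^\ell$ and $c(L)=-L^{-1}$. The
former fix $e_0$ and $e_1$, and the latter exchanges them.
\end{enumerate}
\end{proposition}

\begin{proof}
In each even degree, $ku^*[[x]]/(2+vx)$ is a copy of
$\cO[[vx]]/(2+vx)=\cO$. It follows that $xB$ injects into $B[x^{-1}]$, that
$v=-2/x$ there, and that $B[x^{-1}]$ equals $\cO x^m$ in degree $2m$. The image
of $B^{2m}$ in this group is $2^{\max(0,-m)}\cO x^m$.

Let $h=c_1(L)$. The projective bundle theorem gives
\[ku_\Gamma^*(\PP)=B[h]/\big(h^k(h-x)^k\big).\]
Invert $x$ and set $t=h/x$. Then $L=1+vh=1-2t$, which proves (1).

The sequence \eqref{eq:cofibre} for $\lambda$ gives a long exact sequence
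\[\cdots\to ku_\Gamma^{E+i}(\PP)\xrightarrow{a_\lambda}
ku_\Gamma^{2n+2+i}(\PP)\to ku^{2n+2+i}(\PP)\to\cdots.\]
The second map forgets the action, that is, it sets $x=0$. It is onto for
every $i$, so $a_\lambda$ identifies $ku_\Gamma^{E+i}(\PP)$ with its kernel
$x\cdot ku_\Gamma^{2n+i}(\PP)$. This group is zero for odd $i$. For $i=0$ it
injects into $\cT(\PP)$, and its image is the span of the images of
$x^{-n}B^{2n-2m}h^m$ for $0\le m<2k$. That span is $\cM$, which proves (2).

The operations in (3) are natural and commute with $a_\lambda$, so they act on
$\cA$ and preserve $\cM$. The antilinear map $(z,w)\mapsto(\bar w,\bar z)$
covers $c$ and anticommutes with $(z,w)\mapsto(z,-w)$. Hence
$c^*L\cong\zeta\otimes L^{-1}$, and $\zeta=1+vx=-1$ in $\cT(\PP)$. The last
assertion follows because $e_0$ and $e_1$ are supported at $L=1$ and $L=-1$.
\end{proof}

Write $\cA_\QQ=\cA\otimes\QQ=\cM\otimes\QQ$. By the universal coefficient
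sequence,
\[ku_\Gamma^E(\PP;\QQ/\ZZ)=\cA_\QQ/\cM,\qquad
\cT(\PP;\QQ/\ZZ)=\cA_\QQ/\cA,\]
and the map from the first group to the second is the projection.

\subsection{Classes from Stable Cohomotopy}\label{subsec:sphere}

The unit of $ku$ defines a map from $\pi_\Gamma^E(\PP;\Lambda)$ to
$ku_\Gamma^E(\PP;\Lambda)$. It commutes with $c$, and its image is fixed by
every $\psi^\ell$. The next lemma gives a further constraint.

\begin{lemma}\label{lem:constant}
For $\Lambda=\ZZ$ or $\QQ/\ZZ$, the image of $\pi_\Gamma^E(\PP;\Lambda)$ in
$\cA\otimes\Lambda$ lies in $(\cO e_0\oplus\cO e_1)\otimes\Lambda$.
\end{lemma}

\begin{proof}
Let $L_i$ be the tautological bundle of $F_i$ with the trivial action. As
above, $\cT(F_i)=\cO[t_i]/(t_i^k)$ with $L_i=1-2t_i$. Since $L$ restricts to
$L_0$ and to $\zeta L_1$, the element $t$ restricts to $t_0$ and to $1-t_1$.
So restriction identifies $\cA$ with $\cT(F_0)\times\cT(F_1)$, and we must show
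that the restriction of our class to each $F=F_i$ is constant.

Because $\Gamma$ acts trivially on $F$, taking geometric fixed points gives
\[\colim_m\pi_\Gamma^{m\lambda}(F;\Lambda)\cong\pi^0(F;\Lambda).\]
The inverse regards a nonequivariant stable map as an equivariant one. Our
class therefore restricts to the image of some $\phi\in\pi^0(F;\Lambda)$ under
\begin{equation}\label{eq:composite}
\pi^0(F;\Lambda)\to MU^0(F;\Lambda)\to ku^0(F;\Lambda)\to\cT(F;\Lambda).
\end{equation}
Write the image of $\phi$ in $MU^0(F;\Lambda)$ as $\sum_{m<k}\phi_mh^m$, where
$\phi_m\in MU_{2m}\otimes\Lambda$ and $h=c_1(L_i)$. The last map in
\eqref{eq:composite} sends $vh$ to $-2t_i$. So the image of $\phi$ is
$\sum\gamma(\phi_m)t_i^m$, where $\gamma:MU_*\to\cO$ classifies the formal
group law $y+y'-2yy'$.

This law is strictly isomorphic to the additive law over $\cO$, by the series
\[b(y)=-\tfrac12\log(1-2y)=\sum_{m\ge1}\frac{2^{m-1}}m\,y^m\in\cO[[y]].\]
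The ring $MU_*MU$ represents strict isomorphisms of formal group laws
\cite[Chapter 4 and Appendix A2]{Rav86}. Thus $b$ is classified by a ring map
$\Theta:MU_*MU\to\cO$. It satisfies $\Theta\eta_L=\gamma$, and $\Theta\eta_R$
classifies the additive law, so $\Theta\eta_R$ vanishes in positive degrees.

Since $\phi$ comes from the sphere spectrum, its two images in
$(MU\wedge MU)^0(F;\Lambda)$ agree:
\[\sum\eta_L(\phi_m)h_L^m=\sum\eta_R(\phi_m)h_R^m.\]
Here $h_R$ is the universal strict isomorphism evaluated at $h_L$. Apply
$\Theta$ and substitute $t_i$ for $h_L$. We obtain
\[\sum\gamma(\phi_m)t_i^m=\sum\Theta\eta_R(\phi_m)\,b(t_i)^m=\phi_0,\]
which is constant.
\end{proof}

\begin{lemma}\label{lem:rational}
$\pi_\Gamma^{E+1}(\PP)\otimes\QQ=0$.
\end{lemma}

\begin{proof}
Rational $\Gamma$-equivariant cohomotopy is the sum of a fixed part and a free
part. In this degree the fixed part is $H^1(F_0\sqcup F_1;\QQ)=0$. The free
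part is the $\Gamma$-invariant subspace of $H^{2n+2}(\PP;\QQ)$ twisted by the
orientation character of $E$. It vanishes because $\mu$ acts trivially on
$H^*(\PP;\QQ)$ and reverses the orientation of $E$.
\end{proof}

\section{A Borsuk--Ulam Theorem}\label{sec:bu}

This section proves the following theorem. We introduce two linear functionals
on $\cA$ in Section \ref{subsec:residues}, and use them to treat $q_0\le1$ in
Section \ref{subsec:one} and $q_0=2$ in Section \ref{subsec:two}.

\begin{theorem}\label{thm:bu}
Let $k\ge1$ and $n,q_0\ge0$. Suppose that
\[a_\rho^{q_0}a_\lambda^{2n+1}=0\quad\text{in}\quad
\pi_V^{q_0\rho+(2n+1)\lambda}(\PP_k).\]
Then $q_0\ge1$, and:
\begin{enumerate}
\item If $q_0=1$, then $n\ge2k-1-\alpha(k-1)$.
\item If $q_0=2$ and $k>2^r$ for an integer $r\ge1$, then
$n\ge2^{r+1}-2r-3$.
\end{enumerate}
\end{theorem}

\subsection{Two Residues}\label{subsec:residues}

Let $\Res$ denote the sum of the formal residues at $t=0$ and $t=1$. The series
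\[\theta=\tfrac14\log(1+4s)\]
is a formal coordinate over $\cO\otimes\QQ$ at both points. For $f\in\cA_\QQ$
define
\[\omega(f)=\Res\frac{f\,dt}{s^k},\qquad
\omega'(f)=\Res\frac{f\,d\theta}{\theta^k}.\]
By the residue theorem, $\omega(f)$ is the coefficient of $t^{2k-1}$ in the
representative of $f$ of degree less than $2k$. In particular
$\omega(\cA)\subset\cO$. Put
\[d=2k-1-n.\]

\begin{lemma}\label{lem:residues}
Suppose that $d\ge0$. Then:
\begin{enumerate}
\item $\omega(1)=0$, $\omega(e_1)=-\omega(e_0)$, and
$\nu(\omega(e_0))=\alpha(k-1)$.
\item $\nu(\omega(f))\ge d$ for $f\in\cM$.
\item $\omega(cf)=-\omega(\psi^{-1}f)$ for $f\in\cA$.
\item $\omega'(\psi^\ell f)=\ell^{k-1}\omega'(f)$ for $f\in\cA$ and $\ell$ odd.
\item $\omega'(f)\equiv\omega(f)\pmod 2$ for $f\in\cA$.
\item $\nu(\omega'(f))\ge d/2$ for $f\in\cM$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\omega(1)=0$ and $e_0+e_1=1$. The number $\omega(e_0)$ is the residue
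of $t^{-k}(t-1)^{-k}dt$ at $0$, which is $(-1)^k\binom{2k-2}{k-1}$. Kummer's
theorem now gives (1). Part (2) is immediate from the definition of $\cM$.

For (3), let $c'$ be the substitution $t\mapsto1-t$, which sends $L$ to $-L$.
Then $c=c'\psi^{-1}$, and $c'$ changes the sign of the coefficient of
$t^{2k-1}$.

For (4), note that $L^2=1+4s$. So $L=e^{2\theta}$ near $t=0$ and
$L=-e^{2\theta}$ near $t=1$. At both points $\psi^\ell$ is the substitution
$\theta\mapsto\ell\theta$, and $\omega'(f)$ is the sum of the two coefficients
of $\theta^{k-1}$ in $f$.

For (5) and (6), write $\theta=s\,\beta(2s)$, where
\[\beta(y)=\sum_{m\ge0}\frac{(-2)^m}{m+1}\,y^m\in1+y\,\cO[[y]].\]
Since $d\theta=(1+4s)^{-1}(2t-1)\,dt$, we have
\[\omega'(f)=\omega(Df),\qquad D=(2t-1)(1+4s)^{-1}\beta(2s)^{-k}.\]
Modulo $s^k$, the series $D$ is a polynomial over $\cO$ in $2t$ and
$2s=2t^2-2t$, with constant term $-1$. It is therefore represented by a
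polynomial $\sum D_mt^m$ with $D_0=-1$ and $\nu(D_m)\ge m/2$. In particular
$D\equiv1\pmod2$, which proves (5).

Finally, $\omega(t^{m+i})$ lies in $\cO$ and vanishes for $m+i<2k-1$. Hence
$\nu(\omega'(t^i))\ge(2k-1-i)/2$. On the generators of $\cM$ this gives
\[\nu\big(\omega'(2^{\max(0,\,i-n)}t^i)\big)
\ge\max(0,i-n)+\frac{2k-1-i}2\ge\frac d2.\qedhere\]
\end{proof}

\subsection{The Case $q_0\le 1$}\label{subsec:one}

For a finite $C$-complex $X$, define
\[\Pi_i(X)=\{\Sigma^i\PP_+,\ X_+\wedge S^E\}^V.\]
This is a homology theory in $X$. The Wirthm\"uller isomorphism gives
$\Pi_i(C)=\pi_\Gamma^{E-i}(\PP)$. Under it, translation of $C$ induces the
action of $c$, and the composite
\begin{equation}\label{eq:norm}
\Pi_0(C)\longrightarrow\Pi_0(\pt)=\pi_V^E(\PP)
\xrightarrow{\ \mathrm{res}\ }\pi_\Gamma^E(\PP)
\end{equation}
is $1+c$. Let $u\in\pi_\Gamma^E(\PP)$ be the restriction of $a_E$. Its image in
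$\cM$ is $1$. By \eqref{eq:cofibre}, the hypothesis of Theorem \ref{thm:bu} says
that
\begin{equation}\label{eq:lift}
a_E\in\Pi_0(\pt)\quad\text{lies in the image of}\quad\Pi_0(S(q_0\rho)).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:bu} for $q_0\le1$]
If $q_0=0$ then $u=0$, which is false because $1\ne0$ in $\cM$.

Let $q_0=1$. We may assume that $d\ge0$. Since $S(\rho)=C$, we have
$u=(1+c)y$ for some $y\in\pi_\Gamma^E(\PP)$. By Lemma \ref{lem:constant}, the
image of $y$ in $\cM$ is $n_0e_0+n_1e_1$ with $n_0,n_1\in\cO$. As $c$ exchanges
the idempotents, $n_0+n_1=1$, and so $n_0-n_1$ is a unit. Parts (1) and (2) of
Lemma \ref{lem:residues} give
\[\alpha(k-1)=\nu\big((n_0-n_1)\,\omega(e_0)\big)
=\nu\big(\omega(n_0e_0+n_1e_1)\big)\ge d=2k-1-n.\qedhere\]
\end{proof}

\subsection{The Case $q_0=2$}\label{subsec:two}

Here the hypothesis produces a class with $\QQ/\ZZ$ coefficients.

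\begin{lemma}\label{lem:f}
Under the hypothesis of Theorem \ref{thm:bu} with $q_0=2$, there exists
$f\in\cA_\QQ$ such that:
\begin{enumerate}
\item[(i)] $\psi^\ell f-f\in\cM$ for all odd $\ell$.
\item[(ii)] $(1-c)f-\frac12\in\cM$.
\item[(iii)] $f=\gamma_0e_0+\gamma_1e_1+f_0$, with
$\gamma_0,\gamma_1\in\cO\otimes\QQ$ and $f_0\in\cA$.
\end{enumerate}
\end{lemma}

\begin{proof}
The circle $S(2\rho)$ is obtained from the orbit $C$ by attaching one free
$1$-cell, with stable attaching map $1-c$. With any coefficients there is
therefore an exact sequence
\begin{equation}\label{eq:circle}
\Pi_0(C)\xrightarrow{1-c}\Pi_0(C)\xrightarrow{\ i\ }\Pi_0(S(2\rho))
\longrightarrow\Pi_{-1}(C).
\end{equation}
Let $\xi\in\Pi_0(S(2\rho))$ be a lift of $a_E$, as in \eqref{eq:lift}. The last
group in \eqref{eq:circle} is rationally zero by Lemma \ref{lem:rational}. So
$\xi\otimes1=i(y)$ for some $y\in\Pi_0(C)\otimes\QQ$, and $(1+c)y=u$ by
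\eqref{eq:norm}. Then $y-\frac12u=\frac12(1-c)y$, and hence
\[\xi\otimes1=i(\tfrac12u).\]
The left side is an integral class, so it reduces to zero with $\QQ/\ZZ$
coefficients. By exactness of \eqref{eq:circle} with these coefficients, the
reduction of $\frac12u$ equals $(1-c)\phi$ for some
$\phi\in\pi_\Gamma^E(\PP;\QQ/\ZZ)$.

Let $f\in\cA_\QQ$ represent the image of $\phi$ in $\cA_\QQ/\cM$. Then (i)
holds because $\phi$ is a cohomotopy class, (ii) holds by the choice of $\phi$,
and (iii) is Lemma \ref{lem:constant}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bu} for $q_0=2$]
The hypothesis is inherited by the invariant subspace
$\PP_{2^r+1}\subset\PP_k$. So we may assume that $k=2^r+1$. The claim is then
that $d\le2r+4$, and we may also assume that $d\ge2$.

Take $f$ as in Lemma \ref{lem:f} and put $\gamma=\gamma_0-\gamma_1$. Since the
Adams operations fix $e_0$ and $e_1$, conditions (i) and (ii) become
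\begin{gather}
\psi^\ell f_0-f_0\in\cM\quad\text{for all odd }\ell,\label{eq:adams}\\
\gamma(e_0-e_1)+(1-c)f_0-\tfrac12\in\cM.\label{eq:conj}
\end{gather}
Evaluating \eqref{eq:conj} at $t=0$ gives $\gamma-\frac12\in\cO$. Thus
$2\gamma$ is a unit.

Now apply $\omega$ to \eqref{eq:conj}. By Lemma \ref{lem:residues}(2),(3) and
\eqref{eq:adams} with $\ell=-1$, we have
$\omega(cf_0)\equiv-\omega(f_0)\pmod{2^d}$. Therefore
\[2\gamma\,\omega(e_0)+2\,\omega(f_0)\equiv0\pmod{2^d}.\]
We have $\nu(\omega(e_0))=\alpha(2^r)=1$ and $d\ge2$, so $\omega(f_0)$ is odd.
By Lemma \ref{lem:residues}(5), $\omega'(f_0)$ is odd as well.

Finally, apply $\omega'$ to \eqref{eq:adams} with $\ell=3$. Parts (4) and (6)
of Lemma \ref{lem:residues} give
\[\frac d2\le\nu\big((3^{2^r}-1)\,\omega'(f_0)\big)=\nu(3^{2^r}-1)=r+2.
\qedhere\]
\end{proof}

\begin{remark}\label{rem:limit}
The conditions of Lemma \ref{lem:f} can be met whenever $k\le2^r<n$, by taking
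$f=\frac12t^{2^r}$. Indeed $t^{2^r}\equiv e_1\pmod{2\cA}$, which gives (iii).
Next, $\cM$ is a module over $\cO[2t]$, and $\psi^\ell t=t(\ell+2tg)$ for some
$g\in\cO[2t]$. Since $t^{2^r}(2t)^{2^r}\in2\cM$, raising to the power $2^r$
gives (i). Then (ii) follows from $c=c'\psi^{-1}$ and the congruence
$(1-t)^{2^r}\equiv1+t^{2^r}\pmod{2\cM}$. A bound of slope two for all $k$ would
thus require a different obstruction.
\end{remark}

\section{The Invariant $\ks$ and Equivariant Relative Inequalities}
\label{sec:floer}

Section \ref{subsec:swf} recalls the results from gauge theory that we use.
Section \ref{subsec:kappa} defines $\ks$, and Section \ref{subsec:main} deduces
Theorem \ref{thm:main} from Theorem \ref{thm:bu}.

\subsection{The Seiberg--Witten Floer Spectrum Class}\label{subsec:swf}

The letters $T$ and $U$ will denote sums of copies of $\RR$, $\rho$ and
$\lambda$. A \emph{spectrum class} is represented by a triple $(I,U,b)$, where:
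\begin{enumerate}
\item $I$ is a finite based $G$-CW complex with $I^{S^1}\simeq_GS^U$.
\item $\Pin(2)$ acts freely on $I\setminus I^{S^1}$.
\item $b\in\QQ$.
\end{enumerate}
The triple stands for the formal desuspension $\Sigma^{-U-b\HH}I$. For
$y\in\QQ$ we write $S^{y\HH}=(S^0,0,-y)$. A \emph{local map}
$(I,U,b)\to(I',U',b')$ is a based $G$-map
\[S^{T\oplus U'\oplus(l+b')\HH}\wedge I\longrightarrow
S^{T\oplus U\oplus(l+b)\HH}\wedge I'\]
that is a $G$-homotopy equivalence on $S^1$-fixed sets. Here $T$ is arbitrary,
and $l+b$ and $l+b'$ are nonnegative integers. Local maps can be composed after
suspension. Two classes are \emph{locally equivalent} if there are local maps
in both directions.

The following is proved in \cite[Sections 6 and 7]{Mon22}, which extends the
constructions of \cite{Man03,Kha15} to the group $G$.

\begin{fact}\label{fact:swf}
A spin rational homology sphere with an involution of odd type, together with a
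lift of the involution, determines a spectrum class
$\SWF(Y,\fs,\iota)=(I,U,b)$ with the following properties:
\begin{enumerate}
\item Its restriction to $\Pin(2)$ is Manolescu's Floer spectrum class.
\item Equivariant spin rational homology cobordisms induce local equivalences.
\item Let $(W,\tau)$ be an equivariant spin filling with $b_1(W)=0$, and let
$Q=q_0\rho\oplus q_1\lambda$. Then there is a based $G$-map
\[S^{T\oplus U\oplus(l+b+p/2)\HH}\longrightarrow
S^{T\oplus Q\oplus l\HH}\wedge I,\]
with $l$ and $l+b+p/2$ nonnegative integers. On $S^1$-fixed sets it is the
inclusion $S^{T\oplus U}\subset S^{T\oplus Q\oplus U}$, for a suitable
identification $I^{S^1}\simeq_GS^U$.
\end{enumerate}
For closed $W$, part (3) holds with $(I,U,b)=(S^0,0,0)$; see also \cite{Bry98}.
\end{fact}

In \cite{Mon22} the spinorial suspensions are recorded by two complex
representations, $\HH_{1/2}$ and $\HH_{3/2}$. Both are isomorphic to $\HH$ over
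$\RR$, so we keep only their total multiplicity. Changing the lift of $\iota$
twists the action by the automorphism $\mu\mapsto-\mu$ of $G$. This preserves
$\rho$, $\lambda$ and $\HH$ up to isomorphism, so it does not affect what
follows.

\subsection{Definition and Properties of $\ks$}\label{subsec:kappa}

\begin{definition}
We define $\ks(Y,\fs,\iota)$ to be the least value of $2y$ for which there is a
local map $\SWF(Y,\fs,\iota)\to S^{y\HH}$.
\end{definition}

\begin{proof}[Proof of Theorem \ref{thm:kappa}]
We first show that local maps exist. The complex $I$ is obtained from
$I^{S^1}$ by attaching finitely many cells $G/H\times D^e$ with
$H\cap\Pin(2)=1$. Choose $m$ such that $2m\ge e$ for all of these cells. By
Lemma \ref{lem:isotropy}, each $(S^{U\oplus m\HH})^H$ is a sphere of dimension
at least $2m$. So the map $I^{S^1}\simeq S^U\subset S^{U\oplus m\HH}$ extends
over $I$, cell by cell. This is a local map to $S^{(m-b)\HH}$.

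Manolescu's invariant is monotone under $\Pin(2)$-equivariant local maps, and
takes the value $2y$ on $S^{y\HH}$ \cite[Sections 3 and 4]{Man14}. Hence every
possible value of $2y$ is at least $\kappa(Y,\fs)$. These values lie in one
coset of $2\ZZ$, so the minimum exists and (2) holds.

Part (1) follows from Fact \ref{fact:swf}(2). If the spectrum class is locally
equivalent to $S^{y\HH}$, then $\kappa\le\ks\le2y=\kappa$. An invariant metric
of positive scalar curvature admits no irreducible solutions, and the spectrum
class is then such a sphere \cite[Section 8.1]{Mon22}. This proves (3).
\end{proof}

\begin{example}\label{ex:brieskorn}
Consider $\pm\Sigma(2,3,6m\pm1)$ with either the fibre rotation or complex
conjugation. By the calculations of \cite[Section 8.3]{Mon22}, up to a formal
suspension by $\HH$ the spectrum class is of one of three kinds:
\begin{enumerate}
\item It is locally equivalent to $S^0$.
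\item It is the unreduced suspension of a finite union $Z$ of orbits, each of
which embeds in $S(\HH)$. Manolescu's invariant of this space is $2$.
\item It is the unreduced suspension of an invariant subset $Z'$ of some
$S(m'\HH)$. Manolescu's invariant of this space is $2m'$.
\end{enumerate}
Suspending $Z\to S(\HH)$ and $Z'\subset S(m'\HH)$ gives local maps to $S^\HH$
and $S^{m'\HH}$. So $\ks=\kappa$ in all three cases.
\end{example}

\subsection{Main Theorems}\label{subsec:main}

\begin{lemma}\label{lem:reduction}
Let $k\ge1$ and $l\ge0$, and let $Q=q_0\rho\oplus q_1\lambda$ with $q_1\ge1$.
Suppose that there is a based $G$-map
\[\Psi:S^{T\oplus(k+l)\HH}\longrightarrow S^{T\oplus Q\oplus l\HH}\]
whose restriction to $S^1$-fixed sets represents $\epsilon a_Q$, for a unit
$\epsilon\in\pi_G^0(\pt)$. Then $a_Q=0$ in $\pi_V^Q(\PP_k)$.
\end{lemma}

\begin{proof}
The map $\Psi$ defines a class $[\Psi]\in\{S^{k\HH},S^Q\}^G$. Restricting
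$\Psi$ to $S^T$ shows that
\[a_{l\HH}\cdot\big([\Psi]\,a_{k\HH}-\epsilon a_Q\big)=0.\]
By \eqref{eq:cofibre}, the element in parentheses comes from
$\{S^0,S^Q\wedge S(l\HH)_+\}^G$.

We claim that this group is zero. The cells of $S(l\HH)$ have the form
$G/H\times D^e$ with $H\cap\Pin(2)=1$. The adjoint representation of $G$ is
$\rho$, so the Wirthm\"uller isomorphism gives
\[\{S^0,\ S^{Q\oplus\RR^e}\wedge G/H_+\}^G\cong
\{S^0,\ S^{Q\oplus\rho\oplus\RR^e}\}^H.\]
Since $Q\oplus\rho$ contains $\rho\oplus\lambda$, Lemma \ref{lem:isotropy}
shows that all fixed sets of the sphere on the right are connected. So the
right side vanishes, and the claim follows by induction on cells.

Thus $\epsilon a_Q=[\Psi]\,a_{k\HH}$. The class $a_{k\HH}$ vanishes on
$S(k\HH)$, and therefore so does $a_Q$. Finally, $S^1$ acts freely on $S(k\HH)$
and trivially on $Q$, so that $\pi_G^Q(S(k\HH))\cong\pi_V^Q(\PP_k)$
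\cite[Chapter II]{LMS86}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose a local map $\SWF(Y,\fs,\iota)\to S^{y\HH}$ with
$2y=\ks(Y,\fs,\iota)$. Both $b+y$ and $b+p/2$ are integers, so $k=p/2-y$ is an
integer and $P=2k$ is even. Assume that $k\ge1$.

Put $n=\lfloor q_1/2\rfloor$. Compose the map of Fact \ref{fact:swf}(3) with
the local map, after suspending as needed. If $q_1$ is even, compose also with
$S^0\subset S^\lambda$. The result is a map $\Psi$ as in Lemma
\ref{lem:reduction}, with $Q=q_0\rho\oplus(2n+1)\lambda$. So Theorem
\ref{thm:bu} applies, and $q_0\ge1$.

If $q_0=1$, then
\[q_1\ge2n\ge4k-2-2\alpha(k-1)=2P-2-2\alpha(P-2).\]
Suppose that $q_0=2$. For $N\le2$ the claimed bound is at most zero. For
$N\ge3$ we have $k>2^{N-2}$, and taking $r=N-2$ gives
\[q_1\ge2n\ge2^{r+2}-4r-6=2^N-4N+2.\qedhere\]
\end{proof}

\section{Applications}\label{sec:app}

We now prove Corollary \ref{cor:eleven} and Theorem \ref{thm:genus}, and give
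the examples mentioned in the introduction.

\subsection{Closed Four-Manifolds}

\begin{proof}[Proof of Corollary \ref{cor:eleven}]
Here $P=p=2k$. In case (1), Theorem \ref{thm:main} gives
$q\ge4k-1-2\alpha(k-1)$. This is at least $3k$ when $k\ge1+2\alpha(k-1)$. That
condition holds for $k=5$ and $k=6$ by inspection, and for $k\ge7$ because
$\alpha(k-1)\le\log_2k$. In case (2), $q\ge2^N-4N+4\ge\frac32p$.
\end{proof}

\subsection{Genus Bounds}

We use the following standard computation for double branched covers.

\begin{lemma}[{\cite[Lemma 4.2]{KMT}}]\label{lem:cover}
Let $X$ be a closed oriented smooth 4-manifold with $H_1(X;\ZZ)=0$, and let $A$
be twice a characteristic class. Suppose that
$F\subset X\setminus\mathring B^4$ is a connected oriented surface of genus $g$
that bounds $K$ and represents $A$. Then the double cover branched along $F$
has $b_1=0$ and carries an invariant spin structure. The covering involution is
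of odd type, and
\begin{gather*}
p=\tfrac1{16}A^2-\tfrac14\sigma(X)-\tfrac18\sigma(K),\\
q_0=b_2^+(X),\qquad q_1=b_2^+(X)+g-\tfrac14A^2+\tfrac12\sigma(K).
\end{gather*}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:genus}]
Apply Theorem \ref{thm:main}(2) to the cover in Lemma \ref{lem:cover}. This
gives
\[2+g-\tfrac14A^2+\tfrac12\sigma(K)\ge2^N-4N+2,\]
which is the first assertion.

For $A=2mA_0$ with $m$ odd, we have $P=\frac14m^2A_0^2+O(1)$. Given a large
integer $e$, take the least odd $m>0$ for which $P>2^e$. Then $P/2^e\to1$ as
$e\to\infty$, so $2^N=(2-o(1))P=(\frac18-o(1))A^2$. Hence
$g_{X,A}(K)\ge(\frac38-o(1))A^2$ along this sequence.
\end{proof}

\begin{example}\label{ex:elliptic}
Let $W_m$ be the double cover of $\CC P^1\times\CC P^1$ branched along a smooth
curve of bidegree $(4,4m)$, where $m\ge1$. This is the elliptic surface
$E(2m)$. The curve has square $32m$ and genus $3(4m-1)$, so Lemma
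\ref{lem:cover} with $K$ the unknot gives
\[(p,q_0,q_1)=(2m,\ 1,\ 4m-2).\]
These triples add under equivariant connected sum along the fixed surfaces.
Every such sum therefore satisfies $q_1+2q_0=2p$, with equality in Question
\ref{q:main}. One summand gives $(q_0,q_1)=(1,2p-2)$, and two summands give
$(q_0,q_1)=(2,2p-4)$. A sum of copies of $W_1=K3$ has $q_1=p$ and $q_0=p/2$.
\end{example}

\begin{thebibliography}{HLSX22}

\bibitem[Ada61]{Ada61}
J.~F. Adams, \emph{On Chern characters and the structure of the unitary group},
Proc. Cambridge Philos. Soc. \textbf{57} (1961).

\bibitem[Bar24]{Bar24}
D.~Baraglia, \emph{Equivariant Seiberg--Witten theory}, arXiv:2406.00642.

\bibitem[BF04]{BF04}
S.~Bauer and M.~Furuta, \emph{A stable cohomotopy refinement of Seiberg--Witten
invariants: I}, Invent. Math. \textbf{155} (2004).

\bibitem[Bry98]{Bry98}
J.~Bryan, \emph{Seiberg--Witten theory and $\ZZ/2^p$ actions on spin
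4-manifolds}, Math. Res. Lett. \textbf{5} (1998).

\bibitem[DHL15]{DHL}
B.~Dai, C.-I. Ho and T.-J. Li, \emph{Minimal genus for 4-manifolds with
$b^+=1$}, arXiv:1501.00235.

\bibitem[DM84]{DM84}
D.~M. Davis and M.~Mahowald, \emph{The spectrum $(P\wedge bo)_{-\infty}$},
Math. Proc. Cambridge Philos. Soc. \textbf{96} (1984).

\bibitem[Fur01]{Fur01}
M.~Furuta, \emph{Monopole equation and the $\frac{11}{8}$-conjecture},
Math. Res. Lett. \textbf{8} (2001).

\bibitem[Hak26]{Hak26}
E.~Hakamada, \emph{On intersection forms of spin 4-manifolds with AR homology
sphere boundary}, arXiv:2609.35931.

\bibitem[HLSX22]{HLSX22}
M.~J. Hopkins, J.~Lin, X.~D. Shi and Z.~Xu, \emph{Intersection forms of spin
4-manifolds and the $\Pin(2)$-equivariant Mahowald invariant},
Comm. Amer. Math. Soc. \textbf{2} (2022).

\bibitem[Kat17]{Kat22}
Y.~Kato, \emph{Nonsmoothable actions of $\ZZ_2\times\ZZ_2$ on spin
four-manifolds}, arXiv:1708.08030.

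\bibitem[Kha15]{Kha15}
T.~Khandhawit, \emph{A new gauge slice for the relative Bauer--Furuta
invariants}, Geom. Topol. \textbf{19} (2015).

\bibitem[KMT21]{KMT}
H.~Konno, J.~Miyazawa and M.~Taniguchi, \emph{Involutions, knots, and Floer
K-theory}, arXiv:2110.09258.

\bibitem[LMS86]{LMS86}
L.~G. Lewis, J.~P. May and M.~Steinberger, \emph{Equivariant stable homotopy
theory}, Lecture Notes in Math. 1213, Springer, 1986.

\bibitem[Man03]{Man03}
C.~Manolescu, \emph{Seiberg--Witten--Floer stable homotopy type of
three-manifolds with $b_1=0$}, Geom. Topol. \textbf{7} (2003).

\bibitem[Man14]{Man14}
C.~Manolescu, \emph{On the intersection forms of spin four-manifolds with
boundary}, Math. Ann. \textbf{359} (2014).

\bibitem[MMRS22]{MMRS}
M.~Marengon, A.~N. Miller, A.~Ray and A.~I. Stipsicz, \emph{A note on surfaces
in $\CC P^2$ and $\CC P^2\#\CC P^2$}, arXiv:2210.12486.

\bibitem[Mon22]{Mon22}
I.~Montague, \emph{Seiberg--Witten Floer K-theory and cyclic group actions on
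spin four-manifolds with boundary}, arXiv:2210.08565.

\bibitem[Rav86]{Rav86}
D.~C. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres},
Academic Press, 1986.

\bibitem[Sto89]{Sto89}
S.~Stolz, \emph{The level of real projective spaces},
Comment. Math. Helv. \textbf{64} (1989).

\bibitem[Str03]{Str03}
S.~Strle, \emph{Bounds on genus and geometric intersections from cylindrical
end moduli spaces}, J. Differential Geom. \textbf{65} (2003).

\end{thebibliography}

\end{document}
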